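\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,epigraph}

\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathscr T}}
\newcommand\G{{\mathscr G}}
\newcommand\Ho{{\mathscr H}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\begin{document}
\title{Torsion in Engel groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the elements of finite order in Engel groups.

We prove that they need not form a subgroup: there is an Engel group generated by two elements of order $3$ whose product has infinite order. We also prove that a periodic Engel group need not be a direct product of $p$-groups: there is a simple one generated by an element of order $3$ and an element of order $5$.

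Both results come from a criterion for a hyperbolic group to be residually Engel. If its finite subgroups have odd prime power order, then the only obstruction is a non-trivial cycle of the map $(t,u)\mapsto(t,u^{-1}tu)$ on conjugacy classes of pairs.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\epigraph{The way up and the way down are one and the same.}{Heraclitus, fragment 60}

Nilpotent groups are well understood, and it is natural to ask how far nilpotency may be weakened before their theory breaks down. One of its weakest substitutes is Engel's condition, which asks that every sequence of commutators $[g,h],[[g,h],h],\dots$ reach the identity. In most familiar classes of groups this condition gives back local nilpotency. In general it does not, and one must then examine, theorem by theorem, what remains true.

The most basic of these theorems concerns torsion. In a locally nilpotent group the elements of finite order form a subgroup, and this subgroup is a direct product of $p$-groups. I will show that both statements fail for Engel groups.

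The method shares its use of a finite graph with Bartholdi's work on automaton groups~\cite{bartholdi}. To find out whether an Engel sequence reaches the identity, he renormalizes it after each step, and follows a path in a finite graph of short tuples. The path may reach the trivial vertex, enter a non-trivial cycle, or leave the graph. He uses a cycle to prove that Grigorchuk's group is not Engel.

I set up the same trichotomy in hyperbolic groups, renormalizing by conjugation, and use it to construct groups. A path that leaves the graph turns out to be harmless: the Engel words then fold up in a self-similar manner, and this lets one kill them in a small cancellation quotient. Cycles are therefore the only obstruction, and the main work is to show that these quotients create no new cycle.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Engel groups}
Groups act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Put $E_0(g,h)=g$ and $E_{k+1}(g,h)=[E_k(g,h),h]$. A group is \emph{Engel} (a \emph{nil-group}, in the older literature) if for all its elements $g,h$ there is a $k$ with $E_k(g,h)=1$. It is \emph{$k$-Engel} if the same $k$ serves for all pairs.

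\begin{question}\label{q:main}
Do the elements of finite order of an Engel group form a subgroup? Is a periodic Engel group a direct product of $p$-groups?
\end{question}

\noindent The answer to both parts is negative.

\begin{theorem}\label{thm:1}
Let $m,m'>1$ be powers of odd primes. There is an Engel group generated by two elements $x,y$, of orders $m,m'$, such that $xy$ has infinite order.
\end{theorem}

\begin{theorem}\label{thm:2}
Let $p,q$ be distinct odd primes. There is an infinite simple Engel group, generated by an element of order $p$ and an element of order $q$, in which every element has prime power order.
\end{theorem}

Question~\ref{q:main} belongs to the classical theory of generalized nilpotent groups, for which see~\cite{plotkin,robinson}; a more recent survey of Engel conditions is~\cite{abdollahi}. The answer is positive whenever the group is locally nilpotent. This covers Engel groups that are finite (Zorn), soluble~\cite{gruenberg}, Noetherian~\cite{baer} or compact~\cite{medvedev}. Traustason answered it positively for $4$-Engel groups~\cite{traustason}, before these were known to be locally nilpotent~\cite{hvl}. To my knowledge the general case was open.

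Golod's Engel groups~\cite{golod} are not locally nilpotent, but their two-generator subgroups are nilpotent, and this already implies a positive answer. More generally, elements of coprime orders commute in every residually finite Engel group. A different source of examples is therefore needed.

We use direct limits of hyperbolic groups, in the manner of Gromov and Olshanskii~\cite{gromov,olshanskii}. The element of infinite order is found in a central extension of a periodic group, an idea due to Adian~\cite{adian} and developed by Ashmanov and Olshanskii~\cite{ao}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Engel orbits}
Consider, on pairs of elements of a group, the map
\[\Phi(t,u)=(t,t^u).\]
The \emph{orbit} of $(t,u_0)$ is the sequence $(t,u_k)=\Phi^k(t,u_0)$. It \emph{terminates} if $u_k=t$ for some $k$. This iteration also appears in the proof of J\o rgensen's inequality~\cite{jorgensen}, and its relation to Engel words goes back to Heineken~\cite{heineken}: if $t=h^{-1}$ and $u_0=g$, then by induction
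\begin{equation}\label{eq:engel}
E_k(g,h)=u_k^{h^{k-1}}h\qquad(k\ge1).
\end{equation}
A group is thus Engel precisely when all its orbits terminate.

\begin{definition}
A \emph{cycle} is the orbit of a pair $(t,u)$ with $t\ne u$, such that $\Phi^k(t,u)$ is conjugate to $(t,u)$ for some $k\ge1$.
\end{definition}

A cycle never terminates, so $t^{-1}u$ dies in every Engel quotient. For instance, the braid relation $tut=utu$ gives $\Phi(t,u)=(t,u)^{t^{-1}}$, so $\operatorname{PSL}_2(\Z)$ has a cycle.

If the group acts on a graph or a tree, the \emph{size} of $(t,u)$ is the minimum over all points $x$ of $\max\{d(x,xt),d(x,xu)\}$. It is invariant under conjugation. For the action on a Cayley graph, the conjugacy classes of pairs of size at most $R$ are the vertices of a finite graph, whose edges are given by $\Phi$. This is our version of the graph in~\cite{bartholdi}. Its finiteness shows that \emph{in a finitely generated group without cycles, every orbit either terminates or has size tending to infinity}.

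\begin{definition}
A hyperbolic group is \emph{admissible} if it has no cycle and each of its finite subgroups has odd prime power order.
\end{definition}

\begin{theorem}\label{thm:3}
Every admissible group $G$ has an Engel quotient $\overline G$, all of whose elements have odd prime power order, such that $H_2(G;\Q)\to H_2(\overline G;\Q)$ is injective. Any finite subset of $G$, given in advance, may be made to embed in $\overline G$.
\end{theorem}

\begin{corollary}
A hyperbolic group whose finite subgroups have odd prime power order is residually Engel if and only if it has no cycle.
\end{corollary}

\noindent We record one consequence of the absence of cycles.

\begin{lemma}\label{lem:aut}
In a group without cycles, the normalizer of a finite $p$-subgroup $P$ induces a $p$-group of automorphisms of $P$.
\end{lemma}
\begin{proof}
Let $h$ normalize $P$ and let $g\in P$. By~\eqref{eq:engel}, the pair $(t,u_k)$ is conjugate to $(t,E_k(g,h)t)$, and $E_k(g,h)\in P$. The orbit meets finitely many conjugacy classes, so it terminates. Therefore $h$ acts unipotently on the Frattini quotient of $P$, and induces on $P$ an automorphism of $p$-power order.
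\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Trees}
By a tree we mean a $\Lambda$-tree, for an ordered $\Q$-vector space $\Lambda$; see~\cite{chiswell}. An isometry $g$ has a translation length $|g|$ and a characteristic subtree $C_g$, which is its fixed set if $|g|=0$ and its axis otherwise. One has $d(x,xg)=|g|+2d(x,C_g)$.

An isometry \emph{flips} a non-degenerate segment if it exchanges its endpoints. An isometry of finite odd order flips nothing.

\begin{lemma}\label{lem:tree}
Let $t,u_0$ be isometries of a tree with $|t|=|u_0|=\tau$, and put $I_k=C_t\cap C_{u_k}$.
\begin{enumerate}
\item The size of $(t,u_0)$ is $\tau+d(C_t,C_{u_0})$. If $I_0$ is empty and $[o,q]$ is the bridge from $C_t$ to $C_{u_0}$, then the bridge from $C_t$ to $C_{u_1}$ is $[o,ou_0]$ and passes through $q$. In particular, $\Phi$ doubles the size.
\item Suppose that $\tau>0$ and that $I_0,I_1,I_2$ are non-empty segments. Then $|I_0|,|I_1|\ge\tau$. If $|I_0|>\tau$, then $|I_1|=|I_0|-\tau$.
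\item If moreover $|I_0|=\tau$, then $t$ and $u_1$ have opposite directions on $I_1$, and an element of $u_0\langle t\rangle$ flips a segment $J\subset C_t$ of length $\tau$. If $|I_1|>\tau$, then another one flips a segment centred at an endpoint of $J$.
\item If moreover $|I_1|=\tau$, and $t,u_0$ have opposite directions on $I_0$, then $I_1=I_0t^{-1}$ and $u_0t^2$ flips $I_0t$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $C_{u_1}=C_tu_0$. Statement (1) follows from the displacement formula, since the path $o,q,qu_0,ou_0$ is reduced.

If $x\in I_1$, then $C_t$ contains $[xu_0^{-1},x]$, hence a segment of $C_{u_0}$ of length $\tau$. So $|I_0|\ge\tau$, and likewise $|I_1|\ge\tau$. If $|I_0|>\tau$, then $C_t$ and $C_tu_0$ leave $C_{u_0}$ at different points, so $I_1=I_0\cap I_0u_0$. This proves (2).

Let now $|I_0|=\tau$ and $|I_1|=\ell$. Choose a coordinate $s$ on $C_t$ such that $I_0=[0,\tau]$ and $t$ acts by $s\mapsto s+\tau$. The segment $I_1$ meets $C_{u_0}$ in one point, the forward endpoint of $I_0$ for $u_0$.

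If $u_0$ sends $\tau$ to $0$, it therefore maps $[\tau,\tau+\ell]$ onto $I_1=[-\ell,0]$ by $s\mapsto\tau-s$. Then $u_0t^2$ flips $[\tau,2\tau]$, and if $\ell>\tau$ then $u_0t^3$ flips a segment centred at $2\tau$. If $u_0$ sends $0$ to $\tau$, it maps $[-\ell,0]$ onto $I_1=[\tau,\tau+\ell]$ by the same formula, and we use $u_0t^{-2}$ and $u_0t^{-3}$. In both cases the orientation of $C_t$ is reversed.
\end{proof}

\begin{example}\label{ex:free}
Let $m,m'$ be powers of odd primes. The free product $F=\langle x,y\mid x^m,y^{m'}\rangle$ is admissible.

Indeed, let it act on its Bass--Serre tree. Edge stabilizers are trivial and there is no involution, so there is no flip. Consider a cycle; all its $u_k$ are conjugate to $t$. Lemma~\ref{lem:tree}(1), applied to a pair of maximal size, shows that all the $I_k$ are non-empty. If $\tau=0$, or if some $I_k$ contains a ray, then $t$ and $u_k$ commute and the orbit terminates. Otherwise the shortest $I_k$ has length $\tau$ by (2), and (3) produces a flip.
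\end{example}

\subsection{Limit trees}
We use a variant of the Bestvina--Paulin construction~\cite{paulin}, in which nothing is rescaled. Let groups $G_n$ act on $\delta$-hyperbolic graphs $X_n$, with $\delta$ fixed, and let $\omega$ be a non-principal ultrafilter on $\N$. Words such as ``bounded'' and ``almost all'' refer to $\omega$.

Let $\Lambda$ be the ultrapower of $\R$ modulo the bounded sequences. In the ultraproduct of the $X_n$, identify points at bounded distance. The result is a geodesic, $0$-hyperbolic $\Lambda$-metric space, that is, a tree $\T$. The ultraproduct $\G$ of the $G_n$ acts on it, and the size of a pair in $\T$ is the class of its sequence of sizes.

\begin{lemma}\label{lem:limit}
Suppose that all the $X_n$ are the Cayley graph of one hyperbolic group $G$ without involutions. Then no element of $\G$ flips a segment, and the stabilizer of a direction at a point of $\T$ is virtually cyclic (possibly finite).
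\end{lemma}
\begin{proof}
The action is transitive. The stabilizer of the base point consists of the constant sequences, so it is $G$. Two unbounded sequences define the same direction at this point exactly when their Gromov product is unbounded, so the directions are the points of $\partial G$. Their stabilizers in $G$ are virtually cyclic.

A flip would give an element $g\in G$ exchanging two points of $\partial G$. But $g$ and $g^2$ have the same fixed points in $\partial G$, whether $g$ has infinite or odd order.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Orbits that leave the graph}
A subgroup $L\le G$ is \emph{almost malnormal} if $L\cap L^g$ is finite for all $g\notin L$.

\begin{definition}
A subgroup $L$ of a hyperbolic group is \emph{fillable} at the odd prime $p$ if it is quasiconvex and almost malnormal, its finite subgroups are $p$-groups, and it has a finite normal subgroup $M$ such that $L/M$ is infinite cyclic or a free product of two non-trivial finite cyclic groups.
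\end{definition}

In an admissible group, every element of infinite order lies in a fillable subgroup, namely its maximal virtually cyclic overgroup. That subgroup is finite-by-$\Z$ because there is no involution.

\begin{proposition}\label{prop:escape}
Let $G$ be admissible, let $t$ have finite order, and suppose that the orbit of $(t,u_0)$ does not terminate. Then, for some $k$, the elements $t$ and $u_k$ lie in a common fillable subgroup.
\end{proposition}
\begin{proof}
The size of $(t,u_k)$ tends to infinity. Consider the tree $\T$ of Lemma~\ref{lem:limit}, with sequences indexed by $k$, and let $v_j\in\G$ be the class of $(u_{k-j})_k$ for $j\ge0$. Then $v_j=t^{v_{j+1}}$ has finite order, and has no fixed point in common with $t$. By Lemma~\ref{lem:tree}(1), the bridges from $C_t$ to the $C_{v_j}$ are segments $\sigma_j=[o,q_j]$ with a common origin, and
\begin{equation}\label{eq:fold}
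q_j=ov_{j+1},\qquad\sigma_j=\sigma_{j+1}\cup\sigma_{j+1}v_{j+1}.
\end{equation}
In other words, $v_{j+1}$ folds $\sigma_j$ in half.

\emph{The stabilizer of the bridge.} Let $M_j$ be the pointwise stabilizer of $\sigma_j$. These groups increase and fix a direction at $o$, so by Lemma~\ref{lem:limit} they are eventually equal to a virtually cyclic group $M$. By~\eqref{eq:fold} we have $M_j=M_{j+1}\cap M_{j+1}^{v_{j+1}}$. As $v_j$ has finite order, it normalizes $M$ for all large $j$. Then so does $t=v_{j+1}v_jv_{j+1}^{-1}$, hence so do all the $v_j$, and $M_j=M$ for all $j$.

If $M$ were infinite, then for almost all $k$ the elements $t,u_k$ would normalize an infinite virtually cyclic subgroup of $G$. They would lie in a finite-by-$\Z$ group, generate a finite group, and form a pair of bounded size. So $M$ is finite. Put
\[A=\langle t\rangle M,\qquad B=\langle v_0\rangle M=A^{v_1},\qquad L=\langle A,B\rangle.\]
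The finite groups $A$ and $B$ fix $o$ and $q_0$ respectively, and contain $M$ properly.

\emph{Changing scale.} Let $D$ be the length of $\sigma_0$, and call $\lambda\in\Lambda$ \emph{negligible} if $i|\lambda|<D$ for all $i\in\N$. Keep only the points within an integer multiple of $D$ from $o$, and identify points at negligible distance. This gives an $\R$-tree $\T_0$, scaled so that $\sigma_0$ has length $1$. The subgroup $\G_0$ of $\G$ that preserves it acts as follows.

(a) \emph{There is no flip in $\T_0$.} An element that exchanges the ends of a segment of $\T$ up to negligible errors acts on the middle of that segment by a reflection. It would thus be a flip in $\T$.

(b) \emph{The pointwise stabilizer of $\sigma_0$ in $\T_0$ is $M$.} An element $g$ of this stabilizer acts, in $\T$, on the middle half of $\sigma_0$ by a translation of negligible length $\varepsilon\ge0$. We may assume that the translation is towards $o$. If $\varepsilon>0$, then $v_1g$ flips the segment of length $\varepsilon$ of $\sigma_1$ that ends at $q_1$. So $\varepsilon=0$. Then $g$ fixes $[q_2,q_1]=\sigma_2v_2$, whose stabilizer is $M^{v_2}=M$.

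(c) \emph{In $\T_0$ we have $\sigma_0\cap\sigma_0a=\{o\}$ for $a\in A\setminus M$, and $\sigma_0\cap\sigma_0b=\{q_0\}$ for $b\in B\setminus M$.} Otherwise $a$ would fix some $\sigma_j$ in $\T$. The second assertion follows by conjugating by $v_1$.

By (c) we have $L=A*_MB$, and $T=\sigma_0L\subset\T_0$ is its Bass--Serre tree.

\emph{If $g\in\G_0$ and $T\cap Tg$ contains a line, then $g\in L$.} Identify the line with $\R$, so that the vertices of $T$ on it form $\Z$ and those of $Tg$ form $r+\Z$. Call $z\in\R$ a \emph{centre of radius $\rho$} if some element of $\G_0$ maps $z-s$ to $z+s$ for all $s\in[0,\rho]$. The vertices of $T$ and of $Tg$ are centres of radius $1$. By~\eqref{eq:fold}, the midpoints of the edges of $T$ are centres of radius $\frac12$.

Suppose that $r\notin\frac12\Z$. Using the next two points of $\frac12\Z$ after $r-\frac12$ as centres, we find an element that translates a neighbourhood of $r-\frac12$ by $1$. The centre $r$ gives an element that maps the same neighbourhood to the same image with the opposite orientation. Their quotient is a flip, which contradicts (a).

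Suppose that $r\in\frac12+\Z$. Each half of an edge of $T$ or $Tg$ is a translate of $\sigma_1$, with $o$ sent to the vertex. So $[r,r+\frac12]$ is a translate of $\sigma_1$ in both orientations, and there is again a flip.

Therefore $r\in\Z$, and some element of $LgL$ preserves $\sigma_0$. By (a) and (b) it lies in $M$, so $g\in L$.

\emph{Returning to $G$.} Represent $A,B,M$ by finite subgroups $A^{(k)},B^{(k)},M^{(k)}$ of $G$, and $\sigma_0$ by geodesics $\sigma^{(k)}$ of length $D_k\to\infty$. Put $L^{(k)}=\langle A^{(k)},B^{(k)}\rangle$; it contains $t$ and $u_k$.

Map the Bass--Serre tree of $A^{(k)}*_{M^{(k)}}B^{(k)}$ to the Cayley graph, by sending its edges to the translates of $\sigma^{(k)}$. By (c), adjacent edges are sent to geodesics with endpoints at bounded distance and with Gromov product $o(D_k)$. The local-to-global principle for quasi-geodesics shows that, for almost all $k$, this map is a quasi-isometric embedding and sends lines to within $o(D_k)$ of geodesics. Hence $L^{(k)}$ is this amalgam, and is quasiconvex. Its finite subgroups are $p$-groups for a single odd $p$, because $A^{(k)}$ and $B^{(k)}$ are conjugate in $G$.

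Finally, suppose that for almost all $k$ there is $g_k\notin L^{(k)}$ such that $L^{(k)}\cap(L^{(k)})^{g_k}$ is infinite. This intersection contains an element of infinite order. Its axis is within $o(D_k)$ of a line in the embedded tree, and of a line in the translate of that tree by $g_k$. Multiplying $g_k$ on both sides by elements of $L^{(k)}$, we may assume that these lines contain $\sigma^{(k)}$ and $\sigma^{(k)}g_k$ respectively, and that these two edges are at distance $O(D_k)$. Then $g=(g_k)$ lies in $\G_0\setminus L$, while $T\cap Tg$ contains a line. This is impossible, so $L^{(k)}$ is fillable for almost all $k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Filling without creating cycles}
Throughout this section $G$ is admissible, and $L$ is fillable at $p$, with finite normal subgroup $M$.

The group $L$ has a free normal subgroup $N_0$ of $p$-power index. Indeed $L/M$ has one; let $N$ be the intersection of its preimage with the centralizer of $M$. By Lemma~\ref{lem:aut}, the index of $N$ is a power of $p$. It is the direct product of a free group and a finite abelian $p$-group, so we may take $N_0=[N,N]N^{|M|}$. Put
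\[N_{n+1}=[N_n,N_n]N_n^p,\qquad L_n=L/N_n,\qquad G_n=G/\langle\!\langle N_n\rangle\!\rangle.\]
The $L_n$ are finite $p$-groups, and $\bigcap N_n=1$.

\begin{proposition}\label{prop:fill}
For all large $n$, the group $G_n$ is admissible and the map $H_2(G;\Q)\to H_2(G_n;\Q)$ is injective. Every finite subset of $G$ embeds in $G_n$ for $n$ large enough.
\end{proposition}

This is clear if $L=G$, so we assume $L\ne G$. The proof occupies the rest of the section.

\subsection{Dehn filling}
Fix a finite symmetric generating set $S$ of $G$ such that $S\cap L$ generates $L$. The \emph{cusped graph} $X$ has vertex set $G\times\N$; the second coordinate is the \emph{depth}. Its edges join $(g,j)$ to $(g,j+1)$, join $(g,0)$ to $(sg,0)$ for $s\in S$, and join $(g,j)$ to $(hg,j)$ whenever $h$ is a product of at most $2^j$ elements of $S\cap L$. The sets $Lg\times\N$ are the \emph{horoballs}. Define $X_n$ in the same way from $G_n$ and $L_n$.

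The group $G$ is hyperbolic relative to $L$, by~\cite[Theorem~7.11]{bowditch}. We use the following results, valid for all large $n$.
\begin{enumerate}
\item[(F1)] $L_n$ embeds in $G_n$, the group $G_n$ is hyperbolic, and any finite subset of $G$ given in advance embeds in $G_n$; see~\cite{osin,gm}.
\item[(F2)] $X$ and $X_n$ are $\delta$-hyperbolic, with $\delta$ independent of $n$; see \cite[Proposition~2.3]{agm} and, for groups with torsion, the appendix to~\cite{agol}. A geodesic between two points of a horoball stays uniformly close to a path in that horoball that goes straight up and then straight down; see~\cite[\S3]{gm}.
\item[(F3)] The kernel $K$ of $G\to G_n$ is a free product of conjugates $N_n^g$, one for each coset of $LK$ in $G$; see~\cite{sun}.
\end{enumerate}

By (F3), the group $K$ is free, and
\begin{equation}\label{eq:induced}
H_1(K;\Q)\text{ is the $G_n$-module induced from the $L_n$-module }H_1(N_n;\Q).
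\end{equation}
So $H_2(K;\Q)=0$, and $H_1(G_n;H_1(K;\Q))=0$ by Shapiro's lemma. The Lyndon--Hochschild--Serre spectral sequence shows that $H_2(G;\Q)$ embeds in $H_2(G_n;\Q)$. (Much more general calculations of this kind are in~\cite{ps}.) It remains to prove that $G_n$ is admissible.

Fix an integer $c$, depending only on $\delta$, with two properties. Every finite group of isometries of $X_n$ moves some vertex by at most $c$. An isometry that moves both ends of a geodesic by at most $r$ moves all its points by at most $r+c$.

Note that an element moving a vertex by less than its depth preserves the horoball of that vertex, and so lies in the corresponding conjugate of $L_n$.

\subsection{Finite subgroups}
The first lemma is an instance of Smith theory.

\begin{lemma}\label{lem:fusion}
Two homomorphisms $\phi,\psi$ from a finite $p$-group $P$ to $L$ that agree modulo $N_{i+1}$ are conjugate by an element of $N_i$.
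\end{lemma}
\begin{proof}
The group $L$ acts on a simplicial tree $T$, with finite stabilizers and preserving an orientation. Let $x,y$ be vertices fixed by $\phi(P),\psi(P)$ respectively. The maps $\phi,\psi$ give the same action of $P$ on $T/N_{i+1}$, and on $Y=T/N_i$.

Take a path $\gamma$ in $T/N_{i+1}$ from the image of $x$ to that of $y$. For $e\in P$, the closed path $\gamma-\gamma e$ projects to the zero chain modulo $p$ in $Y$, since $H_1(Y;\mathbb F_p)=N_i/N_{i+1}$. So $\gamma$ projects to a $P$-invariant chain modulo $p$.

Discard from this chain the edges not fixed by $P$. Their orbits have cardinality divisible by $p$, so the boundary at fixed vertices is unchanged. The images of $x$ and $y$ are therefore joined in $Y$ by a path fixed by $P$.

The lift of this path that starts at $x$ is fixed by $\phi(P)$, and ends at $yh$ for some $h\in N_i$. Then $\phi(e)$ and $\psi(e)^h$ both fix $yh$ and agree modulo $N_i$, which acts freely. They are thus equal.
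\end{proof}

\begin{lemma}\label{lem:lift}
For every $r\in\N$ there is an $R$ such that the following holds for all large $n$. Let $\Sigma$ be a tuple in $G_n$, and let $x=(g,j)$ be a vertex of depth at most $r$ that each entry of $\Sigma$ moves by at most $r$. Then $g\Sigma g^{-1}$ lifts uniquely to a tuple $\Sigma_x$ in the ball of radius $R$ of $G$, and relations of length at most $4$ are preserved.

If $x'$ is another such vertex, then $\Sigma_x$ and $\Sigma_{x'}$ are conjugate in $G$, provided that either $\Sigma$ lies in no conjugate of $L_n$, or $\Sigma$ enumerates a finite subgroup.
\end{lemma}
\begin{proof}
Put $j_0=r+c+1$ and $R=j_04^{j_0}$, and let $n\ge1$ be so large that the ball of radius $4R$ embeds in $G_n$. A path of length less than $j_0$, starting at depth at most $j_0$, multiplies the first coordinate by an element of length at most $R$. This proves the first claim. It also defines $\Sigma_y$ for every vertex $y$ of depth at most $j_0$ on a geodesic from $x$ to $x'$.

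Let $y,y'$ be consecutive among these vertices. If they are adjacent, then the two tuples in $G_n$ are conjugate by an element of length at most $R$, and this relation lifts.

Otherwise $y,y'$ have depth $j_0$ and lie in one horoball, which $\Sigma$ preserves. So $\Sigma$ enumerates a finite $p$-group. The paths that measure its displacement at $y$ and $y'$ stay in the horoball, so the entries of $\Sigma_y$ and $\Sigma_{y'}$ lie in $L$. These tuples are conjugate in $L$ modulo $N_n$, hence conjugate in $L$ by Lemma~\ref{lem:fusion}.
\end{proof}

\begin{lemma}\label{lem:finite}
For all large $n$, every finite subgroup $P$ of $G_n$ is a $q$-group for some odd prime $q$, and its normalizer induces a $q$-group of automorphisms of $P$.
\end{lemma}
\begin{proof}
Assume $P\ne1$, and let $h$ normalize $P$. Suppose first that $P$ moves some vertex $x$ of depth at most $c$ by at most $2c$. By Lemma~\ref{lem:lift}, $P$ is isomorphic to the subgroup $P_x$ of $G$. The tuple $P_{xh}$ is conjugate to $P_x$, and is obtained from it by applying the automorphism $e\mapsto heh^{-1}$. This automorphism is thus induced by an element of $G$, and Lemma~\ref{lem:aut} applies.

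Otherwise let $x$ be a vertex that $P$ moves by at most $c$. A geodesic from $x$ to $xh$ stays at depth greater than $c$. So $P$ and $h$ preserve one horoball, and generate a $p$-group.
\end{proof}

\subsection{Cycles}
Suppose that infinitely many $G_n$ have a cycle. Choose $\omega$ concentrated on these indices, and form the limit tree $\T$ of the $X_n$, with the action of $\G$.

Depth and horoballs pass to the limit, and a point of positive depth lies in a unique horoball. By (F2), the segment between two points of a horoball goes up and then down inside it. So distinct horoballs share at most one point, which has depth $0$.

Every point of depth $0$ is a translate of the point $*$ represented by $(1,0)$. By (F1), any given ball about $(1,0)$ in $X$ maps isometrically onto the corresponding ball of $X_n$ for large $n$. As in Lemma~\ref{lem:limit}, the stabilizer of $*$ is therefore $G$, the directions at $*$ are the points of $\partial X$, and no element of $G$ exchanges two of them. The vertical direction is the parabolic point of $L$. Its stabilizer is $L$, and an element of $L$ that fixes a second direction has finite order.

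By Lemma~\ref{lem:finite}, every element of finite order in $\G$ has odd order. Flips do exist in $\T$, because short elements of $L_n$ may have long square roots. They are, however, confined to horoballs.

\begin{lemma}\label{lem:flip}
If $a\in\G$ flips a segment, then $a$ preserves a horoball containing that segment.
\end{lemma}
\begin{proof}
The element $a$ exchanges two directions at the midpoint. The midpoint therefore has positive depth, and $a$ preserves its horoball. If the segment left this horoball, then $a^2$ would fix the exit point, the vertical direction there, and a second direction. Then $a$ would have finite order, hence odd order, and could not be a flip.
\end{proof}

Let $L_\omega\le\G$ be the ultraproduct of the $L_n$. It contains $L$, and $M$ is normal in it.

\begin{lemma}\label{lem:root}
Let $a\in L_\omega\setminus L$ satisfy $a^2\in L$. If $w\in L$ has finite order and $w^a\in L$, then $w\in M$.
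\end{lemma}
\begin{proof}
Suppose that $w\notin M$. Then $L/M$ is a free product, and the centralizer of $w$ in $L$ is finite. For each $i$, the element $a$ has a well-defined image in $L/N_{i+1}$. By Lemma~\ref{lem:fusion} there is $l\in L$, congruent to $a$ modulo $N_i$, with $w^l=w^a$.

Only finitely many $l\in L$ satisfy this equation, so one of them is congruent to $a$ modulo every $N_i$. Since $a^2\in L$ and $\bigcap N_i=1$, we get $a^2=l^2$. Square roots are unique in groups of odd order, so $a=l$, a contradiction.
\end{proof}

Choosing one pair on the cycle of each $G_n$ gives a pair in $\G$. Its first entry $t$ does not depend on the choice, and its second entry is conjugate to $t$. Put $\tau=|t|$. If we choose pairs of maximal size, then $\Phi$ cannot double the size; so by Lemma~\ref{lem:tree}(1) the size is $\tau$. Hence the size is $\tau$, and the characteristic subtrees meet, for \emph{every} choice.

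\emph{Suppose first that $\tau=0$.} There is then an $r$ such that, for almost all $n$, all pairs $(t,u_k)$ on the cycle of $G_n$ have size at most $r/3$. Fix such an $n$, large enough for Lemma~\ref{lem:lift}, and let the vertex $x_k$ realize the size of $(t,u_k)$.

No pair on the cycle lies in a conjugate of the nilpotent group $L_n$, so $x_k$ has depth at most $r$. The element $u_{k+1}$ moves $x_k$ by at most $r$. By Lemma~\ref{lem:lift},
\[\Phi\big((t,u_k)_{x_k}\big)=(t,u_{k+1})_{x_k}\quad\text{is conjugate in $G$ to}\quad(t,u_{k+1})_{x_{k+1}}.\]
The lifts have distinct entries and range over a finite set. So $G$ has a cycle, which is excluded.

\emph{Suppose now that $\tau>0$.} The components of $t$ are then loxodromic. In $G_n$, the axes of $t$ and $u_k$ have no common endpoint. Otherwise these elements would lie in a finite-by-$\Z$ group, which is nilpotent by Lemma~\ref{lem:finite}, and the orbit would terminate. The projection of one axis on the other thus has finite diameter. In $\T$, the two axes meet in a segment whose length is the class of these diameters.

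Choose the pairs so as to minimize this diameter, and let $(t,u_j)_{j\in\N}$ be the resulting orbit in $\G$. By Lemma~\ref{lem:tree}(2) we have $|I_0|=\tau$.

We claim that $|I_j|=\tau$ implies $|I_{j+1}|=\tau$. By Lemmas~\ref{lem:tree}(3) and~\ref{lem:flip}, some segment $J\subset C_t$ of length $\tau$ lies in a horoball $\Ho$. The adjacent segments $Jt^{\pm1}$ lie in the horoballs $\Ho t^{\pm1}$, which differ from $\Ho$ because $t$ is loxodromic. No horoball can then contain a segment of $C_t$ centred at an endpoint of $J$. The same two lemmas give $|I_{j+1}|=\tau$.

After dropping the first pair, Lemma~\ref{lem:tree}(4) applies at every step. It shows that all the elements
\[a_j=t^{-j}u_jt^{j+2}\qquad(j\ge0)\]
flip the same segment $J=I_0t$. They preserve the horoball $\Ho$ that contains $J$. The common endpoint of $J$ and $Jt^{-1}$ lies in two horoballs, so it has depth $0$. After a conjugation we may assume that it is $*$, and that the stabilizer of $\Ho$ is $L_\omega$. Then $a_j\in L_\omega\setminus L$, while every product $a_ia_j$ fixes $J$ and so lies in $L$.

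The recursion $u_{j+1}=t^{u_j}$ reads $a_{j+1}=ta_j^{-1}ta_jt$. It gives $a_jta_{j+1}^{-1}t=t^{-1}a_j$, and hence
\begin{equation}\label{eq:hover}
a_ja_{j+2}=a_jta_{j+1}^{-1}t\,a_{j+1}t=(a_ja_{j+1})^t.
\end{equation}
So $w_j=a_ja_{j+1}$ fixes $Jt^{-1}$ as well as $J$, and therefore has finite order. Since $w_j^{a_j}=a_{j+1}a_j$ and $a_j^2$ lie in $L$, Lemma~\ref{lem:root} gives $w_j\in M$.

It follows that $a_0a_2=a_0w_0^{-1}a_0w_1\in a_0^2M$. By~\eqref{eq:hover} this element has finite order, so $a_0$ has finite order. That order is odd, although $a_0$ is a flip. This contradiction completes the proof of Proposition~\ref{prop:fill}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorems~\ref{thm:3} and~\ref{thm:1}}\label{ss:proof}
Let $G$ be admissible, and enumerate the pairs $(g,h)$ of its elements. We treat them in turn, each time replacing the current group by an admissible quotient.

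If $h$ has infinite order in the current group, apply Proposition~\ref{prop:fill} to a fillable subgroup containing it. Now $t=h^{-1}$ has finite order. If the orbit of $(t,g)$ does not terminate, then Proposition~\ref{prop:escape} puts one of its pairs in a fillable subgroup, to which we apply Proposition~\ref{prop:fill}. That pair then lies in a finite $p$-group, so the orbit terminates.

Each of these quotient maps is injective on $H_2(-;\Q)$, and may be chosen injective on the image of the given finite set. Let $\overline G$ be the direct limit. It is Engel by~\eqref{eq:engel}, and its elements have odd prime power order. Since homology commutes with direct limits, Theorem~\ref{thm:3} is proved.

\medskip
Consider next the admissible group $F=\langle x,y\mid x^m,y^{m'}\rangle$ of Example~\ref{ex:free}. The subgroup $\langle xy\rangle$ is maximal virtually cyclic and torsion-free, so it is fillable at any odd prime $\ell$. By Proposition~\ref{prop:fill}, the triangle group
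\[G=\langle x,y\mid x^m,\,y^{m'},\,(xy)^e\rangle\]
is admissible when $e$ is a large power of $\ell$, and $x,y$ have orders $m,m'$ in it. Let $\overline G$ be given by Theorem~\ref{thm:3}, with $\langle x\rangle\cup\langle y\rangle$ embedded. Write $G=F/K$ and $\overline G=F/\overline K$.

We have $H_1(F;\Q)=H_2(F;\Q)=0$, so the five-term exact sequence gives natural isomorphisms
\[H_2(G;\Q)\cong(K/[K,F])\otimes\Q,\qquad H_2(\overline G;\Q)\cong(\overline K/[\overline K,F])\otimes\Q.\]
Taking coinvariants in~\eqref{eq:induced} shows that the first space has dimension $1$, and is spanned by $(xy)^e$. It embeds in the second. Therefore $xy$ has infinite order in $F/[\overline K,F]$.

This group is generated by $x$ and $y$, which have orders $m$ and $m'$ in it. It is a central extension of an Engel group, so it is Engel. Theorem~\ref{thm:1} is proved.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
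\section{Other examples}
\begin{proof}[Proof of Theorem~\ref{thm:2}]
In the construction of~\S\ref{ss:proof}, take $m=p$ and $m'=q$, and let $\ell$ be a third odd prime. The non-trivial, finitely generated group $\overline G$ has a simple quotient. This quotient is Engel, and its elements have prime power order.

The integers $p,q,e$ are pairwise coprime, so killing either $x$ or $y$ kills the whole group. Hence $x,y$ have orders $p,q$ in the simple quotient. A finite Engel group is nilpotent, and a finite simple nilpotent group has prime order. The quotient is therefore infinite.
\end{proof}

In this group, no two non-trivial elements of coprime orders commute.

Theorem~\ref{thm:3} also applies to every hyperbolic group that is residually a finite $p$-group, for some odd $p$. Indeed $t^{-1}u_{k+1}=[t,t^{-1}u_k]$, so on a cycle the element $t^{-1}u_0$ would lie in every term of the lower central series. For instance, the fundamental class of a closed orientable hyperbolic surface survives in the rational homology of a periodic Engel quotient of its fundamental group.

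%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Closing remarks}
Odd order was used, above all, to control flips. Some restriction is necessary in Theorem~\ref{thm:1}, since two involutions in an Engel group generate a finite group. It is also necessary in Example~\ref{ex:free}, since the free product of cyclic groups of orders $2$ and $3$ has a cycle.

\begin{question}
Is there an Engel group in which two elements of order $4$ have a product of infinite order?
\end{question}

The construction treats one pair at a time, and gives no uniform bound on the length of the Engel words that it kills. I also do not know whether the groups of Theorem~\ref{thm:1} can be made residually finite. The following therefore remains unanswered here.

\begin{question}
Do the elements of finite order form a subgroup in every $k$-Engel group? In every residually finite Engel group?
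\end{question}

Finally, a cycle is a finite certificate, so the existence of one in a given hyperbolic group is semi-decidable.

\begin{question}
Is there an algorithm that decides, from a presentation of a torsion-free hyperbolic group, whether it is residually Engel?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
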